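\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\ZF}{\mathcal{Z}\mathrm{F}}
\newcommand{\bd}{\partial}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\I}[1]{\langle #1\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
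\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\rk}{rk}

\title[Hyperbolic extensions and $\calZ$--factor graphs]{Hyperbolic extensions of free groups and the relative $\calZ$--factor graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose $F$ is a free group of finite rank and $H$ is a subgroup of $\Out(F)$. We give a necessary and sufficient condition, in terms of relative $\calZ$--factor graphs, for the extension of $F$ by $H$ to be hyperbolic. The group $H$ must be hyperbolic and purely atoroidal, and its geodesic rays must converge, injectively, to the boundaries of the graphs determined by the free factors that they coarsely preserve. This is a counterpart for free groups of the theorem of Farb--Mosher and Hamenst\"adt for surface groups. No irreducibility assumption is made on $H$.
\end{abstract}

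\maketitle

\section{Introduction}\label{sec:intro}

Let $F$ be a free group of finite rank at least three. The preimage in $\Aut(F)$ of a subgroup $H \subseteq \Out(F)$ is a group $E_H$ that fits into a short exact sequence
\[
1 \longrightarrow F \longrightarrow E_H \longrightarrow H \longrightarrow 1.
\]
The problem of characterizing the subgroups $H$ for which $E_H$ is hyperbolic is the motivation for the work of Dowdall--Taylor~\cite{DT17,DT18} and of Clay--Uyanik~\cite{CU}, who record it as open. In this paper we give such a characterization.

The model is the case of a closed hyperbolic surface. Farb--Mosher~\cite{FM} and Hamenst\"adt~\cite{Ham} showed that a subgroup of the mapping class group has hyperbolic extension exactly when it is convex cocompact. By Hamenst\"adt~\cite{Ham} and Kent--Leininger~\cite{KeL}, this means that the subgroup quasi-isometrically embeds in the curve graph. Its boundary then embeds in the boundary of that graph.

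For free groups there are two basic necessary conditions. The group $H$ must be hyperbolic~\cite{Mos}, and it must be \emph{purely atoroidal}, that is, no element of infinite order has a nontrivial periodic conjugacy class. Brinkmann proved that these suffice when $H$ is cyclic~\cite{Bri}. In general, hyperbolicity of $E_H$ can be restated as a flaring condition on the lengths of all elements of $F$~\cite{BF,MS}. What one wants is a condition on the actions of $H$ on analogs of the curve graph. Dowdall--Taylor proved that it suffices for $H$ to quasi-isometrically embed in the co-surface graph, or equivalently in the $\calZ$--factor graph of $F$~\cite{DT17,DT18}. This is not necessary, since an atoroidal automorphism may preserve a proper free factor. Further examples containing reducible elements come from the ping-pong constructions of Uyanik~\cite{Uya} and Ghosh--G\"ultepe~\cite{GG}. Clay--Uyanik proposed to account for invariant free factors using the relative $\calZ$--factor graphs of Guirardel--Horbez~\cite{GH22}, and they announced a sufficient condition of this kind~\cite{CU}.

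We show that these graphs give a condition that is both necessary and sufficient. It may happen that $H$ preserves no proper free factor while many of its infinite subgroups do. For this reason we attach free factors to the geodesic rays of $H$ and not to $H$ itself.

A \emph{factor pair} $(A,\calA)$ consists of a nontrivial free factor $A$ of $F$, possibly $F$ itself, and a proper free factor system $\calA$ of $A$, possibly empty. Let $H(A,\calA)$ be the subgroup of $H$ that fixes the conjugacy class of $A$ and each conjugacy class in $\calA$. Outside of a few \emph{sporadic} cases, this group acts on the hyperbolic graph $\ZF(A,\calA)$. The definitions are recalled in Section~\ref{sec:graphs}.

Suppose $H$ is finitely generated and $\gamma$ is a geodesic ray in its Cayley graph. The pair $(A,\calA)$ is \emph{bounded} along $\gamma$ if there are elements $k_t \in H(A,\calA)$ at bounded distance from $\gamma(t)$. In this case the \emph{projection} of $\gamma$ to $\ZF(A,\calA)$ is the sequence $(k_tS)$, where $S$ is any vertex. It is well-defined up to bounded distance. A pair that is bounded along $\gamma$ is \emph{irreducible} along $\gamma$ if no factor pair $(A,\calB)$ with $\calB$ strictly larger than $\calA$ is bounded along $\gamma$. When $H$ is hyperbolic these notions depend only on the endpoint of $\gamma$, and we write $\bd_{(A,\calA)}H \subseteq \bd H$ for the set of points along which $(A,\calA)$ is irreducible.

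Our main theorem is the following.

\begin{theorem}\label{thm:main}
Let $H$ be a subgroup of $\Out(F)$. Then $E_H$ is hyperbolic if and only if $H$ is hyperbolic and purely atoroidal, and the following hold for every non-sporadic factor pair $(A,\calA)$.
\begin{enumerate}
\item\label{item:converge} The projection of any ray ending in $\bd_{(A,\calA)}H$ converges to a point of $\bd\ZF(A,\calA)$.
\item\label{item:inject} The resulting map $\bd_{(A,\calA)}H \to \bd\ZF(A,\calA)$ is injective.
\end{enumerate}
\end{theorem}

If no proper free factor has infinite stabilizer in $H$, then only the pair $(F,\emptyset)$ matters. The conditions then say that $\bd H$ injects into the boundary of the $\calZ$--factor graph, as in the case of surfaces. In general, a hyperbolic extension involves only finitely many graphs up to the action of $H$.

\begin{theorem}\label{thm:finite}
If $E_H$ is hyperbolic, then each subgroup $H(A,\calA)$ is quasi-convex in $H$, and there are only finitely many $H$--orbits of factor pairs for which it is infinite.
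\end{theorem}

When $H$ preserves a filtration of $F$, the proof of Theorem~\ref{thm:main} shows that it is enough to check one graph for each stratum.

\begin{corollary}\label{co:filtration}
Let $H \subseteq \Out(F)$ be finitely generated and purely atoroidal. Suppose $H$ fixes every member of every system in an increasing chain of free factor systems $\emptyset = \calA_0, \calA_1,\ldots,\calA_m = \{[F]\}$. For $[A] \in \calA_{i+1} - \calA_i$, let $\calA_i|_A$ be the set of members of $\calA_i$ that lie in $A$. If each pair $(A,\calA_i|_A)$ is either sporadic or has the property that the orbit map $H \to \ZF(A,\calA_i|_A)$ is a quasi-isometric embedding, then $E_H$ is hyperbolic.
\end{corollary}

The case $m=1$ is the criterion of Dowdall--Taylor, and the case where $H$ is cyclic and the chain is maximal gives Brinkmann's theorem. We point out that Theorem~\ref{thm:main} is a statement about limit points. We do not prove that hyperbolicity of $E_H$ makes $H(A,\calA)$ quasi-isometrically embed in $\ZF(A,\calA)$ once the smaller stabilizers are coned off.

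We end the introduction with an outline of the argument.

\medskip
\noindent{\it Flaring:} The flaring condition fails exactly when some geodesic current has bounded length along a bi-infinite geodesic of $H$ (Section~\ref{sec:flaring}). This reformulation imitates Ma\~n\'e's treatment of quasi-Anosov systems~\cite{Man}. Along a ray where flaring holds, every long segment in a Cayley tree either expands forever or has been shrinking from the start (Section~\ref{sec:segments}). We follow segments using a variant of the operation $f_{\#\#}$ of Handel--Mosher~\cite{HM}. The lines with no expanding segment play the role of Mitra's ending laminations~\cite{Mit}, which Dowdall--Kapovich--Taylor related to dual laminations of trees in the convex cocompact case~\cite{DKT}.

\medskip
\noindent{\it Necessity:} Let $T$ be a limit of the relative Grushko trees along an irreducible ray. The main observation is that an expanding segment determines an elliptic subgroup for $T$, and that this subgroup accounts for every repetition of the segment in a line dual to $T$ (Lemma~\ref{lem:overlap}). Long segments always contain repetitions. From this we deduce that any failure of $T$ to be relatively free and arational produces a larger free factor system that is bounded along the ray (Section~\ref{sec:limit}). The theorem of Clay--Uyanik on bounded projections is used to show that $T$ is not itself a Grushko tree.

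\medskip
\noindent{\it Sufficiency:} A current that is bounded along a geodesic is dual to the limit trees at both ends. The difficulty is that the two ends may preserve different free factors, so that these trees lie in different spaces. We choose the geodesic in a minimal closed set on which flaring fails. Each of its ends is then either recurrent or flaring, and in every case we find a single factor pair that serves for both ends (Section~\ref{sec:sufficiency}).

\section{Trees, laminations and relative factor graphs}\label{sec:graphs}

This section fixes notation and states the results that we quote.

\subsection{Lines and trees}

Let $A$ be a free group of finite rank at least two. A \emph{line} is an unordered pair of distinct points of $\bd A$, called its \emph{ends}. A \emph{lamination} is a nonempty closed invariant set of lines. A line is \emph{carried} by a finitely generated subgroup $P$ if both ends lie in the boundary of one conjugate of $P$. This is a closed condition. A \emph{limit line} of a point $X \in \bd A$ is a limit of lines $g_j^{-1}\ell$, where $\ell$ has $X$ as an end and $g_j \to X$ within bounded distance of $\ell$.

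A \emph{current} is an invariant Radon measure on the space of lines. Every lamination supports a nonzero current, and the multiples of the counting currents of conjugacy classes are dense. If $P$ is a free factor, we identify the currents on $P$ with the currents on $A$ that are supported on lines carried by $P$. We say that such a current is \emph{carried} by $P$.

A \emph{free tree} is the universal cover $R$ of a marked graph for $A$ in which edges have length one and vertices have valence at least three. For a nontrivial finitely generated subgroup $P$, let $R(P)$ be its minimal subtree. The \emph{size} of $P$ in $R$ is the number of edges of $R(P)/P$. Only finitely many conjugacy classes of subgroups have size below a given bound. We will use bounded cancellation~\cite{BFH}: an equivariant Lipschitz map $f$ from $R$ to a very small tree sends any segment $[x,y]$ into the $C\Lip(f)$--neighborhood of $[fx,fy]$, where $C$ depends only on $R$.

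We write $\norm{w}_T$ for translation length, and $\Out(A)$ acts on trees by $\norm{w}_{kT} = \norm{k^{-1}(w)}_T$. The \emph{dual lamination} $\Lambda(T)$ is the (possibly empty) set of limits of axes of nontrivial elements $w_j$ with $\norm{w_j}_T \to 0$.

\begin{theorem}\label{thm:trees}
Let $T$ be a minimal very small $A$--tree.
\begin{enumerate}
\item\label{item:pairing} \textup{(Kapovich--Lustig~\cite{KL09,KL10})} Translation length extends to a continuous pairing $\I{T,\mu}$ between very small trees and currents. It vanishes exactly when $\mu$ is supported in $\Lambda(T)$.
\item\label{item:stabilizers} \textup{(Gaboriau--Levitt~\cite{GaL})} The non-cyclic point stabilizers are finitely generated and fall into finitely many conjugacy classes.
\item\label{item:levitt} \textup{(Levitt~\cite{Lev})} If $T$ is not simplicial, then some finitely generated subgroup acts with dense orbits on a nondegenerate minimal subtree.
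\item\label{item:Q} \textup{(Coulbois--Hilion--Lustig~\cite{CHL07,CHL08})} Suppose $T$ has dense orbits. There is an equivariant map $\calQ$ from $\bd A$ to the union of the completion and the boundary of $T$, sending $\bd\Stab(x)$ to $x$, such that $\{X,X'\} \in \Lambda(T)$ if and only if $\calQ(X) = \calQ(X')$. If a ray to $X$ in a free tree has bounded image under an equivariant map to $T$, then every limit line of $X$ is in $\Lambda(T)$. Two such trees that are related by an equivariant alignment-preserving bijection have the same dual lamination.
\end{enumerate}
\end{theorem}

The next statement comes from the canonical relative JSJ decomposition. That decomposition has a vertex which is rigid or quadratically hanging. A finite-index subgroup of the relative outer automorphism group acts on the vertex group through a finite group in the first case, and through a mapping class group of a surface with boundary in the second.

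\begin{theorem}[{Guirardel--Levitt~\cite[Sections~3.3 and~4]{GL}}]\label{thm:JSJ}
Let $\calP$ be a finite malnormal family of nontrivial, proper, finitely generated subgroups of $A$. If $A$ has no free splitting in which all members of $\calP$ are elliptic, then every outer automorphism fixing their conjugacy classes has a nontrivial periodic conjugacy class.
\end{theorem}

\subsection{Relative factor graphs}

A \emph{free factor system} of $A$ is a set $\calA = \{[A_1],\ldots,[A_k]\}$ of conjugacy classes of nontrivial subgroups with $A = A_1 * \cdots * A_k * F_N$. It is \emph{proper} if $\calA \neq \{[A]\}$. The conjugates of the $A_i$ are the \emph{peripheral factors}. An element, subgroup, line or end is \emph{peripheral} if it lies in, or in the boundary of, a single peripheral factor. A factor pair $(A,\calA)$ is \emph{sporadic} if $A$ is cyclic, or $A = A_1 * A_2$, or $A = A_1 * \ZZ$.

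A \emph{$\calZ$--splitting} of $(A,\calA)$ is a nontrivial minimal simplicial $A$--tree in which the peripheral factors are elliptic and each edge stabilizer is trivial, or cyclic and non-peripheral. It is a \emph{free splitting} if the edge stabilizers are trivial. The non-peripheral vertex stabilizers of free splittings are the \emph{proper free factors of $(A,\calA)$}. The vertices of $\ZF(A,\calA)$ are the $\calZ$--splittings. Two of them are adjacent if they have a common refinement or a common non-peripheral elliptic element. This graph is hyperbolic~\cite{GH22}.

A tree is \emph{relatively free} if its elliptic elements are exactly the peripheral ones. A \emph{Grushko tree} is a relatively free metric free splitting. The Grushko trees form the relative outer space $\calO$, whose closure $\overline{\calO}$ is projectively compact and consists of very small trees~\cite{Hor}. A tree in $\overline{\calO} - \calO$ is \emph{arational} if every proper free factor of $(A,\calA)$ acts simplicially and relatively freely on its minimal subtree. Arational trees have dense orbits. Two of them are \emph{equivalent} if they are related by an equivariant alignment-preserving bijection.

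\begin{theorem}[Guirardel--Horbez]\label{thm:GH}
Let $(A,\calA)$ be non-sporadic.
\begin{enumerate}
\item\label{item:boundary} \cite[Theorem~4]{GH22} Suppose a sequence in $\calO$ converges projectively to $T$. If $T$ is relatively free and arational, then the sequence converges to a point of $\bd\ZF(A,\calA)$, and two such trees give the same point exactly when they are equivalent. Otherwise the sequence has no accumulation point in $\bd\ZF(A,\calA)$.
\item\label{item:duality} \cite{GH19} Let $T,T' \in \overline{\calO}$ with $T$ relatively free and arational. If $\Lambda(T) \cap \Lambda(T')$ contains a non-peripheral line, then $T'$ is relatively free, arational and equivalent to $T$.
\item\label{item:alternative} \cite[Theorems~2 and~5]{GH22} A subgroup of $\Out(A,\calA)$ with bounded orbits in $\ZF(A,\calA)$ virtually fixes the conjugacy class of a non-peripheral element or of a proper free factor of $(A,\calA)$.
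\end{enumerate}
\end{theorem}

Part~\eqref{item:duality} is the unique duality theorem, which is stated in~\cite{GH19} for laminations in the relative boundary. A non-peripheral line of $\Lambda(T)$ is a limit of axes of non-peripheral elements with small translation length, and its ends remain distinct in the relative boundary. It therefore gives a leaf of the relative dual lamination.

\begin{theorem}[{Clay--Uyanik~\cite[Theorem~1.1]{CU}}]\label{thm:CU}
Let $(A,\calA)$ be non-sporadic and let $w$ be non-peripheral. For any $D$, the set of Grushko trees in which a fundamental domain for the axis of $w$ has at most $D$ edges is bounded in $\ZF(A,\calA)$.
\end{theorem}

We will work with a free tree $R$ that is \emph{adapted} to $\calA$. Take a rose for each $A_i$, join the first rose to each of the others by an edge, and attach $N$ further loops to the first. (If $\calA = \emptyset$, take a rose.) The subtrees $R(P)$ of the peripheral factors are pairwise disjoint, and collapsing them gives a Grushko tree $S$. The edges of $R$ that survive are called \emph{non-peripheral}. A line is non-peripheral exactly when it crosses such an edge, and an end is non-peripheral exactly when a ray to it crosses infinitely many. In particular, every non-peripheral end has a non-peripheral limit line. If $(A,\calA)$ is sporadic and $A$ is not cyclic, then $S$ has one orbit of edges and is fixed by $\Out(A,\calA)$.

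\begin{lemma}\label{lem:ends}
Let $T \in \overline{\calO}$ be relatively free, and suppose a finitely generated subgroup $B$ acts with dense orbits on a nondegenerate minimal subtree $T_B$. Then $\Lambda(T_B)$ contains a non-peripheral line, and every such line has a non-peripheral end.
\end{lemma}

\begin{proof}
The group $B$ has hyperbolic elements of arbitrarily small translation length. Their axes in $R$ cross non-peripheral edges of $R(B)$, and these edges fall into finitely many $B$--orbits. After conjugating, a subsequence of the axes converges to a non-peripheral line of $\Lambda(T_B)$.

Suppose the ends of a non-peripheral line of $B$ lie in the boundaries of peripheral factors $P$ and $P'$. Then $P \neq P'$, and the map $\calQ$ for $T_B$ sends the ends to the points fixed by $P$ and $P'$. These points are distinct as $T$ is relatively free, so the line is not in $\Lambda(T_B)$.
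\end{proof}

\subsection{Bounded subgroups}

Fix a finite generating set of $H \subseteq \Out(F)$. A finitely generated subgroup $P \subseteq F$ is \emph{bounded} along a geodesic ray or line $\gamma$ if the set of conjugacy classes $\gamma(t)^{-1}[P]$ is finite. Equivalently, $\gamma$ stays within bounded distance of the stabilizer of $[P]$. If finitely many subgroups are bounded, then $\gamma$ stays near their common stabilizer, and so any subgroup whose conjugacy class has finite orbit under this stabilizer is also bounded. This applies to intersections of their conjugates, to their normalizers, and to the members of the smallest free factor system that carries them.

\begin{lemma}\label{lem:bounded}
Let $H$ be purely atoroidal and let $\gamma$ be a geodesic ray.
\begin{enumerate}
\item\label{item:no cyclic} No nontrivial cyclic subgroup is bounded along $\gamma$.
\item\label{item:elliptic} Suppose $(A,\calA)$ is irreducible along $\gamma$. Then a bounded subgroup of $A$ that is elliptic in a free splitting of $(A,\calA)$ is peripheral.
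\item\label{item:upgrade} Suppose $(A,\calA)$ is irreducible along $\gamma$, and $\calP$ is a finite malnormal family of nontrivial proper bounded subgroups of $A$. If each peripheral factor is conjugate into a member of $\calP$, then all members of $\calP$ are peripheral.
\item\label{item:reducible} If a non-sporadic pair is bounded but not irreducible along $\gamma$, then the projection of $\gamma$ to its $\calZ$--factor graph is bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
The common stabilizer of finitely many bounded subgroups is infinite. As $\Out(F)$ is virtually torsion-free, it contains an element of infinite order, and this element has no nontrivial periodic conjugacy class. This proves~\eqref{item:no cyclic}. For~\eqref{item:elliptic}, the smallest free factor system carrying $\calA$ and the given subgroup is proper and bounded, so it equals $\calA$. For~\eqref{item:upgrade}, the first observation and Theorem~\ref{thm:JSJ} give a free splitting of $A$ in which $\calP$ is elliptic, and we apply~\eqref{item:elliptic}. For~\eqref{item:reducible}, the ray stays near the stabilizer of a larger proper system $\calB$. This stabilizer preserves the nonempty set of free splittings in which $\calB$ is elliptic, which has diameter at most one.
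\end{proof}

\section{Flaring and bounded currents}\label{sec:flaring}

In this section we express hyperbolicity of $E_H$ in terms of currents, and we choose a good witness when it fails. Fix a Cayley tree $R_F$ of $F$. For $h \in H$ set $\norm{\mu}_h = \I{hR_F,\mu}$, and use the same notation for elements of $F$. Along an edge of the Cayley graph of $H$, these lengths change by a bounded factor. A current is \emph{bounded} along $\gamma$ if $\sup_t \norm{\mu}_{\gamma(t)} < \infty$.

Let $\kappa > 1$. A positive function $a$ on an interval of integers is \emph{$(n,\kappa)$--flaring} if $\max_{\abs{s-t} \leq n} a(s) \geq \kappa\, a(t)$ whenever $[t-n,t+n]$ lies in the interval.

\begin{lemma}\label{lem:sequence}
Suppose $a$ is $(n,\kappa)$--flaring and its consecutive values differ by a factor of at most $C$. If $p \leq t-N$ and $q \geq t+N$, then $\max\{a(p),a(q)\} \geq C^{-n}\kappa^{\lfloor N/n \rfloor} a(t)$.
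\end{lemma}

\begin{proof}
By induction, the maximum of $a$ on $[t-jn,t+jn]$ is at least $\kappa^j a(t)$ for $jn \leq N$. The maximum on $[p,q]$ is attained within $n$ of an endpoint, as otherwise there would be a larger value.
\end{proof}

\begin{proposition}\label{prop:flaring}
Let $H \subseteq \Out(F)$.
\begin{enumerate}
\item\label{item:flaring necessary} If $E_H$ is hyperbolic, then $H$ is hyperbolic and purely atoroidal, and there are $n$ and $\kappa$ such that $t \mapsto \norm{w}_{\gamma(t)}$ is $(n,\kappa)$--flaring for all geodesics $\gamma$ and all $w \neq 1$.
\item\label{item:flaring sufficient} If $H$ is hyperbolic and no nonzero current is bounded along a bi-infinite geodesic, then $E_H$ is hyperbolic.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose $E_H$ is hyperbolic. Then $H$ is hyperbolic~\cite{Mos}, and it is purely atoroidal since $E_H$ does not contain $\ZZ^2$. By Mj--Sardar~\cite[Proposition~5.8]{MS}, there are $n$ and $\kappa > 1$ with the following property. If two isometric lifts to $E_H$ of a geodesic of length $2n$ are far apart in the middle fiber, then they are at least $\kappa$ times as far apart in one of the two end fibers. Applying this to a lift and its translate by $w^m$, and letting $m \to \infty$, gives~\eqref{item:flaring necessary}.

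For~\eqref{item:flaring sufficient}, we claim that the functions $t \mapsto \norm{w}_{\gamma(t)}$ are all $(n,2)$--flaring for some $n$. If not, there are geodesics $\gamma_n$ on $[-n,n]$ with $\gamma_n(0) = 1$, and currents of length one at the identity and length at most two all along $\gamma_n$. A subsequence converges to a nonzero current that is bounded along a bi-infinite geodesic, proving the claim. By Lemma~\ref{lem:sequence} there is $N$ such that $\max\{\norm{w}_{\gamma(p)},\norm{w}_{\gamma(q)}\} \geq 2\norm{w}_{\gamma(0)}$ whenever $p \leq -N$ and $q \geq N$. This is the conjugacy flaring condition of Dowdall--Taylor. It implies that $E_H$ flares as a bundle over $H$~\cite[Section~8]{DT18}, and hence that $E_H$ is hyperbolic~\cite[Theorem~4.3]{MS}.
\end{proof}

Let $A$ be a non-cyclic free factor that is bounded along a ray or line $\gamma$. We say that $A$ \emph{flares} along $\gamma$ if there are $n$ and $\kappa$ such that $t \mapsto \norm{w}_{\gamma(t)}$ is $(n,\kappa)$--flaring for all nontrivial $w \in A$. When $\gamma$ is a ray, we allow an initial segment to be discarded.

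\begin{proposition}\label{prop:witness}
Suppose $H$ is hyperbolic and purely atoroidal, and $E_H$ is not hyperbolic. Then there are a bi-infinite geodesic $\gamma$, a free factor $A$, and a nonzero current $\mu$ carried by $A$, with $A$ and $\mu$ bounded along $\gamma$, such that the following hold.
\begin{enumerate}
\item\label{item:least rank} No free factor of smaller rank that is bounded along $\gamma$ carries a nonzero current that is bounded along $\gamma$.
\item\label{item:dichotomy} For each of the two rays of $\gamma$, either $A$ flares along the ray, or every subgroup that is bounded along the ray is bounded along all of $\gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:flaring}\eqref{item:flaring sufficient} there is a triple $(\gamma,A,\mu)$ as in the first sentence of the conclusion, with $A = F$. Let $r$ be the least rank of $A$ among all such triples. Then $r \geq 2$ by Lemma~\ref{lem:bounded}\eqref{item:no cyclic}, and~\eqref{item:least rank} holds for every triple of rank $r$.

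For $D > 0$, let $\Omega$ be the space of pairs $(\gamma,[A])$ where $\gamma$ is a bi-infinite geodesic with $\gamma(0) = 1$, and $A$ is a free factor of rank $r$ with size at most $D$ in every tree $\gamma(t)R_F$. This space is compact. It has a shift homeomorphism $\theta$, which advances $\gamma$ by one step and translates both coordinates by $\gamma(1)^{-1}$. Call $(\gamma,[A])$ a \emph{peak} if $A$ carries a current $\mu$ with $\norm{\mu}_{\gamma(0)} = 1$ and $\norm{\mu}_{\gamma(t)} \leq 2$ for all $t$. The peaks form a closed set, which is nonempty for large $D$. By compactness, there is a minimal closed invariant set $Y \subseteq \Omega$ among those that contain a peak. Fix a peak $(\gamma,[A]) \in Y$ with its current $\mu$.

We verify~\eqref{item:dichotomy} for the forward ray, the other being symmetric. Let $Y^+ \subseteq Y$ be the forward limit set of $(\gamma,[A])$. If $A$ does not flare along the ray, then there are $t_n \to \infty$ and nontrivial $w_n \in A$ with $\norm{w_n}_{\gamma(s)} \leq 2\norm{w_n}_{\gamma(t_n)}$ for $\abs{s - t_n} \leq n$. Translating, normalizing and passing to a limit gives a peak in $Y^+$. Hence $Y^+ = Y$ by minimality, and so every $\theta^t(\gamma,[A])$ lies in $Y^+$.

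Fix $D'$. For a geodesic $\gamma'$ with $\gamma'(0)=1$, let $e(\gamma')$ be the number of conjugacy classes of subgroups that have size at most $D'$ in $\gamma'(s)R_F$ for all $s \geq 0$. The function $e$ is bounded and upper semicontinuous, and $e(\theta^t\gamma)$ is nondecreasing in $t$. Since $\theta^t\gamma$ is a limit of $\theta^s\gamma$ along a sequence $s \to \infty$, we have $e(\theta^t\gamma) \geq \lim_{s \to \infty} e(\theta^s\gamma)$. Thus $e(\theta^t\gamma)$ is constant. It follows that a subgroup with size at most $D'$ along the forward ray has size at most $D'$ along all of $\gamma$.
\end{proof}

\section{Segments along a flaring path}\label{sec:segments}

We now pass from the growth of conjugacy classes to the growth of individual segments. Throughout, $A$ is a free factor of rank at least two.

\subsection{Shadows}

A \emph{segment} in a free $A$--tree $R$ is a finite geodesic edge path $\sigma$ with at least one edge. We write $\abs{\sigma}$ for its length and $[\sigma]$ for the set of lines containing it. An orientation of $\sigma$ determines the sets $U^-(\sigma),U^+(\sigma) \subset \bd A$ of ends behind it and beyond it. The \emph{shadow} $\sigma^{R'}$ of $\sigma$ in another free tree $R'$ is the union of the edges of $R'$ that separate $U^-(\sigma)$ from $U^+(\sigma)$. These are the edges crossed by every line in $[\sigma]$.

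The shadow is empty or a segment, its formation is equivariant, and $\sigma^R = \sigma$. If $\tau \subseteq \sigma^{R'}$ is a segment, then $[\sigma] \subseteq [\tau]$, and so
\begin{equation}\label{eq:monotone}
\tau^{R''} \subseteq \sigma^{R''} \quad \text{for every free tree } R''.
\end{equation}

\begin{lemma}\label{lem:shadow}
Let $R$ and $R'$ be free trees.
\begin{enumerate}
\item\label{item:order} If two segments of a line in $R$ have no common edge, then their shadows in $R'$ have no common edge and occur in the same order along the line.
\item\label{item:mass} For any segment $\sigma \subset R$ and current $\mu$, we have $\abs{\sigma^{R'}}\,\mu[\sigma] \leq \abs{\sigma}\,\I{R',\mu}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Orient the line and suppose $\sigma$ precedes $\tau$. The terminal vertex of $\sigma$ has a direction that leaves the line, and an end $z$ in this direction lies in $U^+(\sigma) \cap U^-(\tau)$. In $R'$, the projection of $z$ to the line comes after every edge of $\sigma^{R'}$ and before every edge of $\tau^{R'}$. This proves~\eqref{item:order}.

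Fix an edge $e$ of $R'$ and a line that crosses it. By~\eqref{item:order}, the translates of $\sigma$ on this line whose shadows contain $e$ pairwise share an edge, so there are at most $\abs{\sigma}$ of them. Therefore
\[
\#\{g \in A \mid e \subseteq g\sigma^{R'}\}\;\mu[\sigma] \leq \abs{\sigma}\,\mu[e].
\]
Summing over representatives $e$ of the orbits of edges gives~\eqref{item:mass}.
\end{proof}

\subsection{Expanding and shrinking segments}

Suppose $A$ flares along $\gamma$. Choose elements $k_t \in H(A,\emptyset)$ at bounded distance from $\gamma(t)$ and a free $A$--tree $R$. On $A$, translation length in $k_tR$ is uniformly comparable to $\norm{\cdot}_{\gamma(t)}$. Keep only every $N$th term for a large $N$, and reindex. By Lemma~\ref{lem:sequence} we obtain a sequence of trees $R_t$ with
\begin{equation}\label{eq:flaring}
\max\{\norm{w}_{R_{t-1}},\norm{w}_{R_{t+1}}\} \geq 3\norm{w}_{R_t} \quad \text{for all } w \in A,
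\end{equation}
whenever $t-1$ and $t+1$ are both indices. The pairs $(R_t,R_{t+1})$ fall into finitely many $\Out(A)$--orbits. We call $(R_t)$ a \emph{flaring path following $\gamma$}, and a \emph{flaring ray} if it is indexed by $t \geq 0$. A subgroup of $A$ is bounded along $\gamma$ if and only if its size in $R_t$ is bounded. We write $\sigma^t$ for the shadow of $\sigma$ in $R_t$.

Any segment $\sigma \subset R_t$ extends, by a bounded number of edges, to a fundamental domain for the axis of some $w \in A$. Bounded cancellation gives $\abs{\sigma^{t\pm1}} \geq \norm{w}_{R_{t\pm1}} - c$ for a uniform constant $c$. Thus by~\eqref{eq:flaring} there is an integer $L \geq 1$ such that
\begin{equation}\label{eq:segments}
\max\{\abs{\sigma^{t-1}},\abs{\sigma^{t+1}}\} \geq 2\abs{\sigma} \quad \text{whenever } \abs{\sigma} \geq L.
\end{equation}
An \emph{$L$--segment} is a segment of length $L$.

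\begin{definition}
A segment $\sigma \subset R_t$ with $\abs{\sigma} \geq L$ is \emph{expanding} if $\abs{\sigma^{t+1}} \geq 2\abs{\sigma}$, and \emph{shrinking} otherwise. A line is \emph{contracting} if it contains no expanding segment in any $R_t$.
\end{definition}

\begin{lemma}\label{lem:dichotomy}
Let $\sigma \subset R_t$. If $\sigma$ is expanding, then $\abs{\sigma^u} \geq 2^{u-t}L$ for all $u \geq t$. If $\sigma$ is shrinking, then $\abs{\sigma^s} \geq 2^{t-s}L$ for all $s \leq t$.
\end{lemma}

\begin{proof}
Suppose $\sigma$ is expanding and let $\tau = \sigma^{t+1}$. Then $\tau^t \subseteq \sigma$ by~\eqref{eq:monotone}, so $\tau$ is expanding by~\eqref{eq:segments}. Suppose $\sigma$ is shrinking and let $\tau = \sigma^{t-1}$. Then $\abs{\tau} \geq 2\abs{\sigma}$ by~\eqref{eq:segments}, and $\tau$ is shrinking since $\tau^t \subseteq \sigma$. Both claims follow by induction and~\eqref{eq:monotone}.
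\end{proof}

Let $P$ be non-cyclic and finitely generated. An \emph{arc} of $P$ in $R$ is a segment of $R(P)$ whose interior contains no branch point of $R(P)$. Its length is at most the size of $P$, and the size of $P$ is at most $3\rk(P)$ times the length of its longest arc. If $\sigma$ is an arc, then $U^-(\sigma)$ and $U^+(\sigma)$ partition $\bd P$ nontrivially, and each edge of a shadow of $\sigma$ induces the same partition. Hence a nonempty shadow of an arc is an arc.

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Cyclic free factors have finite stabilizers, so consider a non-cyclic free factor $B$. Let $\gamma$ be a geodesic with endpoints in the stabilizer of $[B]$. By Proposition~\ref{prop:flaring}\eqref{item:flaring necessary} and Lemma~\ref{lem:sequence}, the trees $R_t = \gamma(tN)R_F$, for $0 \leq t \leq m$, form a flaring path for $F$, with $N$ and $L$ independent of $\gamma$ and $B$. The size of $B$ in $R_0$ and $R_m$ is bounded in terms of $B$. If $B$ has an arc of length at least $L$ in $R_t$ with $t<m$, then by Lemma~\ref{lem:dichotomy} it has an arc of length at least $2^{\min\{t,m-t\}}L$ in $R_0$ or $R_m$. So $B$ has size at most $3\rk(F)L$ in $R_t$ except when $t$ is within a bounded distance, depending on $B$, of $0$ or $m$.

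It follows that the classes $\gamma(t)^{-1}[B]$ lie in a finite set that does not depend on $\gamma$. Applying this to $A$ and the members of $\calA$ at once shows that $H(A,\calA)$ is quasi-convex. If $H(A,\calA)$ is infinite, then we may take $\gamma$ arbitrarily long. Its middle gives a translate of $(A,\calA)$ all of whose members have size at most $3\rk(F)L$ in $R_F$, and there are finitely many such pairs.
\end{proof}

\begin{lemma}\label{lem:ray}
Let $(R_t)$ be a flaring ray.
\begin{enumerate}
\item\label{item:axis} Let $w \neq 1$. For large $t$, every $L$--segment of the axis of $w$ in $R_t$ is expanding. Moreover $\norm{w}_{R_t} \to \infty$.
\item\label{item:arcs} Let $P$ be non-cyclic and finitely generated. For large $t$, every arc of $P$ in $R_t$ of length at least $L$ is expanding.
\item\label{item:currents} If $\I{R_t,\mu}$ is bounded, then $\mu$ is supported on contracting lines. If $\mu$ is supported on contracting lines, then $\I{R_t,\mu} \to 0$.
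\item\label{item:carrier} Suppose the ends of a contracting line $\ell$ lie in $\bd G$, where $G$ is finitely generated, and do not both lie in the boundary of a proper free factor of $G$. Then $G$ is bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
For any current $\mu$, Lemmas~\ref{lem:shadow}\eqref{item:mass} and~\ref{lem:dichotomy} give
\begin{align}
\mu[\tau] &\leq 2^{-t}\I{R_0,\mu} &&\text{if $\tau \subset R_t$ is a shrinking $L$--segment},\label{eq:shrink}\\
2^{u-t}L\,\mu[\sigma] &\leq \abs{\sigma}\,\I{R_u,\mu} &&\text{if $\sigma \subset R_t$ is expanding and $u \geq t$}.\label{eq:expand}
\end{align}
Applying these to the counting current of $w$ proves~\eqref{item:axis}. The first claim of~\eqref{item:currents} follows from~\eqref{eq:expand}. The second follows by summing~\eqref{eq:shrink} over the orbits of $L$--segments in $R_t$ with positive measure, whose number is bounded independently of $t$. For~\eqref{item:arcs}, a shrinking arc in $R_t$ gives an arc of length at least $2^tL$ in $R_0$.

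For~\eqref{item:carrier}, the group $G$ is not cyclic by~\eqref{item:axis}. The image of $\ell$ crosses every edge of $R_t(G)/G$, since otherwise it would lie in a proper subgraph. Hence every arc of $G$ lies on a translate of $\ell$ and is not expanding. By~\eqref{item:arcs}, all arcs of $G$ have length less than $L$ when $t$ is large.
\end{proof}

\subsection{Contracting laminations}

The next lemma is used in the proof of sufficiency. It says that a lamination of contracting lines cannot avoid the free factors that are bounded along the ray.

\begin{lemma}\label{lem:peripheral line}
Let $H$ be purely atoroidal, let $(A,\calA)$ be irreducible along a ray $\gamma$ with $\calA \neq \emptyset$, and let $(R_t)$ be a flaring ray following $\gamma$. Then every lamination $\Lambda_0$ consisting of contracting lines contains a peripheral line.
\end{lemma}

\begin{proof}
Suppose not. By compactness there is $b$ such that, for each line of $\Lambda_0$ and each peripheral factor $P$, the projection of the line to $R_0(P)$ has diameter at most $b$.

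Let $\Gamma_t$ be the graph whose vertices are the $L$--segments of $R_t$ that lie on lines of $\Lambda_0$. Two are adjacent if their union is a segment of length $L+1$ on such a line. The action of $A$ on $\Gamma_t$ is free and cocompact.

\medskip\noindent{\it Claim.} For large $t$, the stabilizer of each component of $\Gamma_t$ meets each peripheral factor trivially.

\begin{proof}[Proof of Claim]
As $\calA$ is bounded, there are finitely many possibilities for the triple $(R_t,\Gamma_t,\calA)$ up to $\Out(A)$. So there is $D$, independent of $t$, with the following property. If the claim fails at time $t$, then there are a peripheral factor $P$, a nontrivial $a \in P$ with $\norm{a}_{R_t} \leq D$, and a path of length at most $D$ in $\Gamma_t$ from some vertex $\tau$ to $a\tau$.

Each vertex of this path is shrinking, so it has a nonempty shadow in $R_0$. Adjacent vertices lie on a common line of $\Lambda_0$, so the projections of their shadows to $R_0(P)$ lie in a set of diameter at most $b$. Therefore $\norm{a}_{R_0} \leq bD$. Only finitely many conjugacy classes satisfy this bound, and by Lemma~\ref{lem:ray}\eqref{item:axis} each of them has length greater than $D$ in $R_t$ for large $t$.
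\end{proof}

Fix such a $t$ and a line $\ell \in \Lambda_0$. The $L$--segments of $\ell$ lie in one component of $\Gamma_t$. Its stabilizer acts cocompactly on it, so the stabilizer is finitely generated and its boundary contains the ends of $\ell$. Let $G$ be a free factor of this stabilizer, of least rank, whose boundary contains the ends of $\ell$. Then $G$ is bounded by Lemma~\ref{lem:ray}\eqref{item:carrier}.

Since $G$ has finite height~\cite{GMRS}, there is a collection of distinct cosets $g_1G,\ldots,g_mG$ in $A$, with $m$ maximal, such that $G' = \bigcap_i g_iGg_i^{-1}$ is nontrivial. If $G' \cap gG'g^{-1} \neq 1$, then $g$ permutes these cosets by maximality, and so it normalizes $G'$. The normalizer $G''$ of $G'$ contains $G'$ with finite index, and hence is malnormal. It is bounded, and by the Claim it meets every peripheral factor trivially. In particular $G'' \neq A$. The family consisting of $G''$ and representatives of $\calA$ now contradicts Lemma~\ref{lem:bounded}\eqref{item:upgrade}.
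\end{proof}

\section{Limit trees and the proof of necessity}\label{sec:limit}

In this section we assume that $E_H$ is hyperbolic, and we verify the conditions of Theorem~\ref{thm:main}. Let $(A,\calA)$ be a non-sporadic pair that is irreducible along a ray $\gamma$. By Proposition~\ref{prop:flaring}\eqref{item:flaring necessary}, $A$ flares along $\gamma$. We build a flaring ray $(R_t)$ following $\gamma$ from an adapted tree and elements of $H(A,\calA)$. Then each $R_t$ is adapted to $\calA$ and collapses to a Grushko tree $S_t$ with edges of length one. The sequence $(S_t)$ is a subsequence of the projection of $\gamma$, with bounded gaps.

Fix a \emph{limit tree} $T = \lim S_u/\lambda_u \in \overline{\calO}$, where $u$ runs through a subsequence. All limits in $u$ are taken along this subsequence. Since non-peripheral elements have length at least one in $S_u$, the numbers $\lambda_u$ are bounded away from zero.

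\subsection{Expanding segments and elliptic subgroups}

Let $\tau \subset R_t$ be expanding. For $u \geq t$ choose a vertex of the nonempty segment $\tau^u$, and let $p_u$ be its image in $S_u$. Set
\[
G_\tau = \{ g \in A \mid d_{S_u}(p_u,gp_u)/\lambda_u \to 0\}.
\]

\begin{lemma}\label{lem:overlap}
The set $G_\tau$ is a subgroup that fixes a point of $T$. If a line of $\Lambda(T)$ contains both $\tau$ and $g\tau$, then $g \in G_\tau$.
\end{lemma}

\begin{proof}
By the triangle inequality $G_\tau$ is a subgroup, and its elements are elliptic in $T$. So each of its finitely generated subgroups fixes a point, and the non-cyclic ones fix exactly one point since arc stabilizers are cyclic. Hence $G_\tau$ fixes a point.

Let $D$ be an integer larger than the diameter of $\tau \cup g\tau$. Suppose the axis of $w$ in $R_t$ contains $\tau$ and $g\tau$. Then $g\tau$ lies between $w^{-D}\tau$ and $w^D\tau$ and shares no edge with them. By Lemma~\ref{lem:shadow}\eqref{item:order} the same is true of their shadows, which lie on the axis of $w$ in $R_u$. Collapsing to $S_u$ gives $d_{S_u}(p_u,gp_u) \leq D\norm{w}_{S_u}$. If $\tau$ and $g\tau$ lie on a line of $\Lambda(T)$, then $w$ can be chosen with $\norm{w}_T$ arbitrarily small, and so $g \in G_\tau$.
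\end{proof}

Let $M$ be large enough that every segment of length $M$ in any $R_t$ contains two distinct $L$--segments in the same $A$--orbit.

\begin{lemma}\label{lem:relatively free}
The tree $T$ is relatively free.
\end{lemma}

\begin{proof}
We first show that a non-cyclic point stabilizer $P = \Stab(x)$ is bounded. If it is not, then by Lemma~\ref{lem:ray}\eqref{item:arcs} there is an arc $\sigma$ of $P$ in some $R_t$ that has length at least $M$ and all of whose $L$--segments are expanding. It contains $L$--segments $\tau$ and $g\tau$ with $g \neq 1$. A nontrivial element of $P$ cannot preserve the maximal arc containing $\sigma$, so $g \notin P$. Choose non-commuting $w_1,w_2 \in P$ whose axes contain $\sigma$. These axes lie in $\Lambda(T)$, so Lemma~\ref{lem:overlap} gives $g,w_1,w_2 \in G_\tau$. The only point fixed by both $w_1$ and $w_2$ is $x$. Hence $g$ fixes $x$, which is a contradiction.

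Next, let $w \neq 1$ be elliptic and not a proper power. By Lemma~\ref{lem:ray}\eqref{item:axis}, for large $t$ we have $\norm{w}_{R_t} > M$ and every $L$--segment of the axis of $w$ is expanding. So the axis contains expanding segments $\tau$ and $g\tau$ with $g \notin \I{w}$. By Lemma~\ref{lem:overlap}, $w$ lies in the non-cyclic elliptic subgroup $G_\tau$. It follows that every nontrivial elliptic element lies in a non-cyclic point stabilizer.

Let $\calP$ be a set of representatives for the conjugacy classes of non-cyclic point stabilizers. It is finite by Theorem~\ref{thm:trees}\eqref{item:stabilizers}. If two distinct points have non-cyclic stabilizers, then the intersection of these stabilizers is cyclic and bounded, and hence trivial by Lemma~\ref{lem:bounded}\eqref{item:no cyclic}. So $\calP$ is malnormal. Each peripheral factor is bounded, hence non-cyclic, and so it is conjugate into a member of $\calP$. By Lemma~\ref{lem:bounded}\eqref{item:upgrade}, all members of $\calP$ are peripheral.
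\end{proof}

\begin{lemma}\label{lem:limit lines}
Let $X$ be a non-peripheral end of a line $\ell \in \Lambda(T)$. Then no expanding segment has infinitely many translates on $\ell$ that tend to $X$. Consequently, every limit line of $X$ is contracting.
\end{lemma}

\begin{proof}
Suppose $\tau$ is expanding and $\ell$ contains $\tau$ and translates $g_j\tau$ tending to $X$. By Lemma~\ref{lem:overlap} each $g_j$ lies in $G_\tau$, which is peripheral by Lemma~\ref{lem:relatively free}. Then $X = \lim g_j$ is peripheral, a contradiction. For the last statement, any segment in a limit line of $X$ has infinitely many translates on $\ell$ tending to $X$.
\end{proof}

\subsection{Arationality}

The space $\calO$ need not be locally compact, so it requires an argument to see that $T$ lies in its boundary.

\begin{lemma}\label{lem:unbounded}
There is $w \in A$ for which $\norm{w}_{S_t}$ is unbounded.
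\end{lemma}

\begin{proof}
If $\calA = \emptyset$ this is Lemma~\ref{lem:ray}\eqref{item:axis}. Assume that $\calA \neq \emptyset$ and that all these lengths are bounded. For distinct peripheral factors $P$ and $P'$, let $d_t(P,P')$ be the distance between their fixed vertices in $S_t$. It equals $\frac12\norm{pp'}_{S_t}$ for any nontrivial $p \in P$ and $p' \in P'$, so it is bounded in $t$. Choose $P \neq P'$ to minimize the positive integer $\limsup_t d_t(P,P')$. Let $\beta_t$ be the segment in $R_t$ that joins $R_t(P)$ to $R_t(P')$.

We claim that $\abs{\beta_t}$ is bounded. The edges of $\beta_t$ are those that separate $\bd P$ from $\bd P'$, so the shadow in $R_u$ of a segment of $\beta_t$ lies in $\beta_u$. By Lemma~\ref{lem:dichotomy}, for large $t$ every $L$--segment of $\beta_t$ is therefore expanding. The number of non-peripheral edges in $\beta_t$ is bounded. So if $\abs{\beta_t}$ is unbounded, then some $\beta_t$ contains an expanding segment $\tau$ that lies in $R_t(P'')$ for a third peripheral factor $P''$. For every $u \geq t$, the nonempty segment $\tau^u$ lies in $\beta_u \cap R_u(P'')$. Thus the vertex of $S_u$ fixed by $P''$ lies strictly between those fixed by $P$ and $P'$, and $d_u(P,P'') \leq d_u(P,P') - 1$. This contradicts minimality and proves the claim.

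An adapted tree has finitely many orbits of pairs of peripheral subtrees at distance below a given bound. By the claim, $\gamma$ therefore stays near the subgroup $K \subseteq H(A,\calA)$ that fixes the pair $(P,P')$ up to simultaneous conjugation in $A$. The non-peripheral element $pp'$ has the same length in all trees of the orbit $KS_0$. By Theorem~\ref{thm:CU}, this orbit is bounded in $\ZF(A,\calA)$. By Theorem~\ref{thm:GH}\eqref{item:alternative}, $K$ virtually fixes the conjugacy class of a non-peripheral element or of a proper free factor of $(A,\calA)$. This element or factor is bounded along $\gamma$, contrary to Lemma~\ref{lem:bounded}\eqref{item:no cyclic} or~\eqref{item:elliptic}.
\end{proof}

\begin{proposition}\label{prop:arational}
The tree $T$ is relatively free and arational.
\end{proposition}

\begin{proof}
We first show that $T \notin \calO$. Let $w$ be as in Lemma~\ref{lem:unbounded} and let $q \geq 1$. Choose $t$ such that every $L$--segment of the axis of $w$ in $R_t$ is expanding and $\norm{w}_{S_t}$ is large compared to $q$. By the pigeonhole principle, a fundamental domain for the axis contains, in order, coherently oriented translates $g_1\tau,\ldots,g_q\tau$ of an $L$--segment $\tau$, such that no two share an edge and $\tau$ contains a non-peripheral edge. Put $g_{q+1} = wg_1$. By Lemma~\ref{lem:shadow}\eqref{item:order}, the points $g_1p_u,\ldots,g_{q+1}p_u$ occur in order along the axis of $w$ in $S_u$. Hence
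\[
\sum_{i=1}^q \norm{g_i^{-1}g_{i+1}}_{S_u} \leq \sum_{i=1}^q d_{S_u}(g_ip_u,g_{i+1}p_u) = \norm{w}_{S_u}.
\]
So some $g_i^{-1}g_{i+1}$ has length at most $\norm{w}_T/q$ in $T$. This element is non-peripheral, because its axis in $R_t$ contains $\tau$. As $q$ is arbitrary, $T$ is not a Grushko tree.

By Lemma~\ref{lem:relatively free}, it remains to show that each proper free factor $B$ of $(A,\calA)$ acts simplicially on its minimal subtree. Suppose it does not. By Theorem~\ref{thm:trees}\eqref{item:levitt} and Lemma~\ref{lem:ends}, some line of $\Lambda(T)$ carried by $B$ has a non-peripheral end. Let $\ell$ be a non-peripheral limit line of this end. It is carried by $B$, and it is contracting by Lemma~\ref{lem:limit lines}. A free factor of $B$ of least rank that carries $\ell$ is non-peripheral, and it is bounded by Lemma~\ref{lem:ray}\eqref{item:carrier}. This contradicts Lemma~\ref{lem:bounded}\eqref{item:elliptic}.
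\end{proof}

\begin{lemma}\label{lem:unique}
Any two limit trees of $(S_t)$ are equivalent.
\end{lemma}

\begin{proof}
We claim that a contracting line $\ell$ has bounded image under an equivariant map $R_0 \to T$. Since $S_u/\lambda_u$ converges, there are equivariant maps $f_u \colon R_0 \to S_u$ whose Lipschitz and cancellation constants are at most $C\lambda_u$ for some $C$. Let $\sigma = [x,y]$ be a segment of $\ell$ in $R_0$. If $\abs{\sigma^u} \geq L$, then $\sigma^u$ is shrinking, and so $\abs{\sigma} \geq 2^uL$ by Lemma~\ref{lem:dichotomy} and~\eqref{eq:monotone}. Thus $\abs{\sigma^u} < L$ for large $u$. By bounded cancellation, an edge of $[f_ux,f_uy]$ at distance more than $C\lambda_u$ from its endpoints is crossed by every line in $[\sigma]$, so it comes from an edge of $\sigma^u$. Therefore
\[
d_{S_u}(f_ux,f_uy) \leq 2C\lambda_u + L + 2 \quad \text{for large } u.
\]
Extend $\sigma$ by a bounded number of edges to a fundamental domain for the axis of some $w$. The inequality bounds $\norm{w}_T$ independently of $\sigma$. The claim now follows from bounded cancellation for the map $R_0 \to T$.

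Let $T'$ be another limit tree. By Lemmas~\ref{lem:ends} and~\ref{lem:limit lines}, $\Lambda(T')$ contains a non-peripheral contracting line, and by Lemma~\ref{lem:ends} again this line has a non-peripheral end $X$. A non-peripheral limit line of $X$ lies in $\Lambda(T')$, which is closed and invariant. It also lies in $\Lambda(T)$, by the claim and Theorem~\ref{thm:trees}\eqref{item:Q}. So $T$ and $T'$ are equivalent by Theorem~\ref{thm:GH}\eqref{item:duality}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, necessity]
The group $H$ is hyperbolic and purely atoroidal by Proposition~\ref{prop:flaring}\eqref{item:flaring necessary}. Every subsequence of $(S_t)$ has a further subsequence that converges projectively. By Proposition~\ref{prop:arational}, Lemma~\ref{lem:unique} and Theorem~\ref{thm:GH}\eqref{item:boundary}, all of these converge to the same point of $\bd\ZF(A,\calA)$. This proves condition~\eqref{item:converge}.

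For condition~\eqref{item:inject}, join two distinct points of $\bd_{(A,\calA)}H$ by a geodesic, and let $(R_t)_{t \in \ZZ}$ be a flaring path of adapted trees following it. Its two halves are flaring rays, with limit trees $T^+$ and $T^-$. If the two points have the same image, then $T^+$ and $T^-$ are equivalent, and so $\Lambda(T^+) = \Lambda(T^-)$ by Theorem~\ref{thm:trees}\eqref{item:Q}. By Lemma~\ref{lem:ends}, this lamination contains a line with a non-peripheral end $X$. Some $L$--segment of $R_0$ has infinitely many translates on this line that tend to $X$. By~\eqref{eq:segments}, this segment is expanding for one of the two rays. This contradicts Lemma~\ref{lem:limit lines}.
\end{proof}

\section{Proof of sufficiency}\label{sec:sufficiency}

We begin by showing that a bounded current identifies the two ends of a geodesic in the boundary of any relative $\calZ$--factor graph that detects it. No flaring is assumed here.

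\begin{proposition}\label{prop:same end}
Let $H$ be finitely generated and purely atoroidal, and let $(A,\calA)$ be bounded along a bi-infinite geodesic $\gamma$. Suppose $A$ carries a current $\mu$ that is bounded along $\gamma$ and whose support contains a non-peripheral line. Then the following hold.
\begin{enumerate}
\item\label{item:not sporadic} The pair $(A,\calA)$ is not sporadic.
\item\label{item:same end} Suppose the projection of the forward ray converges to $\zeta \in \bd\ZF(A,\calA)$. Suppose also that either the projection of the backward ray converges to a point of $\bd\ZF(A,\calA)$, or $\norm{\mu}_{\gamma(t)} \to 0$ as $t \to -\infty$. Then the projection of the backward ray accumulates on $\zeta$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:bounded}\eqref{item:no cyclic}, $A$ is not cyclic. Choose $k_t \in H(A,\calA)$ at bounded distance from $\gamma(t)$ and an adapted tree $R$ with collapse $S$. Put $R_t = k_tR$ and $S_t = k_tS$. Then $\I{S_t,\mu} \leq \I{R_t,\mu}$, and the latter is uniformly comparable to $\norm{\mu}_{\gamma(t)}$.

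Suppose the pair is sporadic, so that $S_t = S$ for all $t$. Some non-peripheral edge $e$ of $R_0$ has $\mu[e] > 0$. By Poincar\'e recurrence, there is a segment $\sigma \subset R_0$ with $\mu[\sigma] > 0$ whose first and last edges are $e$ and $we$, coherently oriented, for some $w \neq 1$. Each $R_t$ collapses to $S$, so it has an edge $e_t$ inducing the same partition of $\bd A$ as $e$. The shadow of $\sigma$ in $R_t$ contains $e_t$ and $we_t$, and hence has length at least $\norm{w}_{R_t}$. By Lemma~\ref{lem:shadow}\eqref{item:mass}, $\norm{w}_{R_t}$ is bounded. This contradicts Lemma~\ref{lem:bounded}\eqref{item:no cyclic} and proves~\eqref{item:not sporadic}.

For~\eqref{item:same end}, let $T^+$ and $T^-$ be limits of $S_t/\lambda_t$ along subsequences tending to $+\infty$ and $-\infty$. As before, the $\lambda_t$ are bounded away from zero. If a limit tree is arational, then it has non-peripheral elements of arbitrarily small length, and so $\lambda_t \to \infty$ along its subsequence.

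By Theorem~\ref{thm:GH}\eqref{item:boundary}, $T^+$ is relatively free and arational and represents $\zeta$. Hence $\I{T^+,\mu} = \lim \I{S_t,\mu}/\lambda_t = 0$. In the backward direction, our hypothesis gives either $\lambda_t \to \infty$ or $\I{S_t,\mu} \to 0$, so $\I{T^-,\mu} = 0$ as well. By Theorem~\ref{thm:trees}\eqref{item:pairing}, the support of $\mu$ lies in $\Lambda(T^+) \cap \Lambda(T^-)$. By Theorem~\ref{thm:GH}\eqref{item:duality}, $T^-$ is relatively free, arational and equivalent to $T^+$. So the corresponding subsequence of the backward ray converges to $\zeta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, sufficiency]
Suppose that $H$ satisfies the conditions of the theorem and that $E_H$ is not hyperbolic. Let $\gamma$, $A$ and $\mu$ be given by Proposition~\ref{prop:witness}.

\medskip\noindent{\it Claim.} After possibly reversing $\gamma$, there are a proper free factor system $\calA$ of $A$ and a current $\nu$ carried by $A$ with the following properties.
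\begin{itemize}
\item[(a)] The pair $(A,\calA)$ is bounded along $\gamma$ and irreducible along the forward ray.
\item[(b)] The current $\nu$ is bounded along $\gamma$, and its support contains a non-peripheral line.
\item[(c)] Either $(A,\calA)$ is irreducible along the backward ray, or $\norm{\nu}_{\gamma(t)} \to 0$ as $t \to -\infty$.
\end{itemize}

\begin{proof}[Proof of Claim]
First suppose that $A$ does not flare along one of the rays, which we take to be the forward ray. Let $\calA$ be maximal among the proper free factor systems of $A$ that are bounded along this ray, and let $\nu = \mu$. By Proposition~\ref{prop:witness}\eqref{item:dichotomy}, $\calA$ is bounded along all of $\gamma$, which gives~(a). The restriction of $\mu$ to the lines carried by a member of $\calA$ is bounded along $\gamma$, so it vanishes by Proposition~\ref{prop:witness}\eqref{item:least rank}. This gives~(b). If $A$ flares along the backward ray, then $\norm{\mu}_{\gamma(t)} \to 0$ as $t \to -\infty$ by Lemma~\ref{lem:ray}\eqref{item:currents}. If it does not, then any system that is bounded along the backward ray is bounded along $\gamma$, and so $(A,\calA)$ is irreducible along the backward ray. This gives~(c).

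Now suppose that $A$ flares along both rays, and choose a flaring ray following each. By Lemma~\ref{lem:ray}\eqref{item:currents}, the lines in the support of $\mu$ are contracting for both. Let $\Lambda_0$ be a minimal lamination in this support, and let $\nu$ be a nonzero current supported on $\Lambda_0$. By the same lemma, $\norm{\nu}_{\gamma(t)} \to 0$ as $t \to \pm\infty$.

Let $B$ be a free factor of $A$ of least rank that carries a line of $\Lambda_0$. Since $\Lambda_0$ is minimal, $B$ carries $\nu$. By Lemma~\ref{lem:ray}\eqref{item:carrier}, $B$ is bounded along both rays. So $B = A$ by Proposition~\ref{prop:witness}\eqref{item:least rank}, and no line of $\Lambda_0$ is carried by a proper free factor of $A$. By Lemma~\ref{lem:peripheral line}, a maximal proper system of $A$ that is bounded along the forward ray must be empty. Thus (a), (b) and~(c) hold with $\calA = \emptyset$.
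\end{proof}

By Proposition~\ref{prop:same end}\eqref{item:not sporadic}, the pair $(A,\calA)$ is not sporadic. By~(a) and condition~\eqref{item:converge}, the projection of the forward ray converges to some $\zeta \in \bd\ZF(A,\calA)$. By~(c) and condition~\eqref{item:converge}, Proposition~\ref{prop:same end}\eqref{item:same end} applies to $\nu$, so the projection of the backward ray accumulates on $\zeta$. In particular this projection is unbounded, and $(A,\calA)$ is irreducible along the backward ray by Lemma~\ref{lem:bounded}\eqref{item:reducible}. The two endpoints of $\gamma$ are therefore distinct points of $\bd_{(A,\calA)}H$ that both map to $\zeta$. This contradicts condition~\eqref{item:inject}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:filtration}]
We may assume that $H$ is infinite and that $\calA_1 \neq \emptyset$. A member $A$ of $\calA_1$ is not cyclic, as $H$ is purely atoroidal. So $H$ quasi-isometrically embeds in $\ZF(A,\emptyset)$ and is hyperbolic.

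Suppose a nonzero current $\mu$ is bounded along a bi-infinite geodesic $\gamma$. Let $i$ be least such that $\mu$ gives positive measure to the lines carried by some $[A] \in \calA_{i+1}$. Then $[A] \notin \calA_i$, and the restriction of $\mu$ to these lines satisfies the hypotheses of Proposition~\ref{prop:same end} for the pair $(A,\calA_i|_A)$. So this pair is not sporadic, and $\gamma$ projects to a quasi-geodesic in its $\calZ$--factor graph. The two ends of this quasi-geodesic converge to distinct points, contradicting Proposition~\ref{prop:same end}\eqref{item:same end}. Hence $E_H$ is hyperbolic by Proposition~\ref{prop:flaring}\eqref{item:flaring sufficient}.
\end{proof}

\end{document}
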